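\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\Hi}{\mathsf{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dt}{D_t^{1/2}}
\renewcommand{\L}{\mathrm{L}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Avg}{Avg}
\DeclareMathOperator{\RE}{Re}

\title[$\L^p$ bounds for Stokes operators with rough coefficients]{$\L^p$ bounds for Stokes operators with rough coefficients in Lipschitz domains}
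\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove $\L^p$ resolvent bounds for the Stokes system with bounded measurable coefficients and no-slip conditions in a bounded Lipschitz domain in $\R^n$. For $|1/p-1/2|<1/n+\eps$ they hold if and only if the Helmholtz projection is bounded on $\L^p$, and they come with maximal regularity and a bounded $\mathrm{H}^\infty$-calculus. The number $1/n$ is optimal for $n\ge3$. For the classical Stokes operator it can be raised to $3/(2n)$. This extends Shen's solution of Taylor's conjecture to all dimensions $n\le9$ and covers every $1<p<\infty$ in convex domains in $\R^3$. If the coefficients also depend measurably on time, the equivalence holds for $|1/p-1/2|<1/(n+2)$. In the proof, energy estimates are used on small scales only, and on large scales each non-local term is measured in a geometry of its own. The localization in time adapts the method of Baadi, Egert and Kosmala.
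\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Resolvent estimates for the Stokes operator are the starting point of the $\L^p$ theory of viscous incompressible flow. They produce the analytic semigroup on which the construction of mild solutions rests, and in square function form they yield maximal regularity.

Let $\Omega\subseteq\R^n$, $n\ge2$, be a bounded Lipschitz domain. We consider the system
\begin{equation}\label{eq:system}
 zu-\Div(A\nabla u)+\nabla\pi=f,\quad \Div u=0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
\end{equation}
with bounded, measurable and elliptic coefficients $A$, and we ask for which $p$ the estimate
\begin{equation}\label{eq:goal}
 |z|\,\|u\|_p\le C\|f\|_p
\end{equation}
holds uniformly for $z$ in a sector. We ask the same question for the non-autonomous system, in which $z$ is replaced by $\lambda^{-2}+\partial_t$ and $A=A(x,t)$.

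There are two natural obstructions to \eqref{eq:goal}. As $z\to\infty$, the field $zu$ tends to the Helmholtz projection $\PP f$, so $\PP$ has to be bounded on $\L^p$. Moreover, solutions of systems with measurable coefficients need not be integrable much beyond the Sobolev exponent. Our main result shows that there are no others.

\subsection{History}

For $A=\mathrm{Id}$ and smooth domains, \eqref{eq:goal} holds for all $1<p<\infty$ by the work of Solonnikov \cite{Sol} and Giga \cite{Giga}. Geng and Shen \cite{GS-C1} extended this to $\mathrm{C}^1$ domains. In unbounded domains of uniform class $\mathrm{C}^3$, Geissert, Heck, Hieber and Sawada \cite{GHHS} showed that the Helmholtz decomposition is enough to generate the Stokes semigroup.

In a Lipschitz domain, $\PP$ is bounded for $3/2-\eps<p<3+\eps$, and for $n\ge3$ this range is optimal \cite{FMM}. Taylor \cite{Tay} conjectured that for $n=3$ the Stokes semigroup is analytic in the same range; see \cite{Deu} for counterexamples outside of it. Shen \cite{Shen} proved the conjecture by means of layer potentials and Rellich identities. In dimension $n\ge3$ his range is
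\[
 \Bigl|\frac1p-\frac12\Bigr|<\frac1{2n}+\eps,
\]
which is smaller than the range for $\PP$ as soon as $n\ge4$. The $\mathrm{H}^\infty$-calculus in this range is due to Kunstmann and Weis \cite{KW}, and planar domains are treated in \cite{GT,GS-infty}. In convex domains $\PP$ is bounded for all $p$ \cite{GS-convex}. For these domains and $n\geq3$ we know of no improvement of Shen's range under no-slip conditions; see \cite{Tol-convex} for conditions of Neumann type.

For measurable coefficients, Rellich identities are not available and the known results concern $\Omega=\R^n$. Tolksdorf \cite{Tol-nonlocal} reached $|1/p-1/2|<1/n$ with a non-local Caccioppoli inequality, and Haardt \cite{Haardt} recently added an $\eps$. Both use that the pressure is given by a Calder\'on--Zygmund operator. As far as we know, neither boundaries nor measurable dependence on time have been treated in these ranges.

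\subsection{Main ideas and contributions}

The usual passage from $\L^2$ to $\L^p$ requires off-diagonal decay of integrable order. This cannot be expected here, since it would lead to $\L^p$ bounds for $\PP$ that are false. In the non-autonomous case there is a second non-local operator, the half-order derivative $\Dt$, whose kernel decays only like $|t|^{-3/2}$.

Baadi, Egert and Kosmala \cite{BEK} overcame the second difficulty for parabolic equations on $\R^{n+1}$. Their idea is to give up on a single geometry. They use cubes on small scales and, on large scales, regions shaped after the non-local operator. They cut off in space and in time separately, estimate the non-local tails in $\L^p$ itself rather than by interpolation with $\L^2$, and sum these tails with an iterated maximal function.

We apply this principle to $\Dt$. The half-order derivative acts along columns $B\times\R$ and the pressure acts along slices $\Omega\times\{t\}$. A cut-off in space commutes with the former and a cut-off in time commutes with the latter. We therefore localize in space first and in time afterwards.

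What we have to add is the treatment of the pressure. Let $\lambda$ be the viscous length, that is, $\lambda=|z|^{-1/2}$ in \eqref{eq:system}. On balls of radius $R=K\lambda$ with $K$ large, the energy estimate closes up to small errors and one further term. That term involves only the part of $u$ that varies on the scale $R$. On this scale the viscosity is negligible, and \eqref{eq:system} is close to $zu+\nabla\pi=f$. The term can therefore be estimated on the whole slice, directly in $\L^p$, by the bound for $\PP$. No pointwise or off-diagonal decay of the pressure is needed. For time-independent coefficients, only this spatial argument is used.

That the pressure is better behaved in averages above the viscous length also plays a key role in the work of Geng and Shen \cite{GS-infty} on $\L^\infty$ estimates for $A=\mathrm{Id}$.

\subsection{Main results and strategy}

We write $\A=-\PP\Div A\nabla$ if $A$ is independent of time, and $\omega<\pi/2$ for the angle of its form. In general, we put
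\[
 \HH=\partial_t-\PP\Div A\nabla,\qquad \E_\lambda=(1+\lambda^2\HH)^{-1}\PP,\qquad \D=(\nabla,\Dt).
\]
Precise definitions are in Section~\ref{S2}. A family of operators is \emph{$\mathcal R$-bounded on $\L^p$} if
\[
 \Bigl\|\Bigl(\sum_k|T_kf_k|^2\Bigr)^{1/2}\Bigr\|_p\le C\Bigl\|\Bigl(\sum_k|f_k|^2\Bigr)^{1/2}\Bigr\|_p
\]
for all finite choices of $T_k$ from the family and $f_k\in\L^2\cap\L^p$. This property implies uniform boundedness, and it passes to the adjoint family on $\L^{p'}$.

\begin{thm}\label{thm:main}
Let $\Omega\subseteq\R^n$, $n\ge2$, be a bounded Lipschitz domain, let $A$ satisfy \eqref{eq:elliptic}, and let $1<p<\infty$.
\begin{enumerate}[(1)]
\item \textbf{Time-independent coefficients:} There is $\eps>0$, depending on $\Omega$ and $A$, with the following property. If $|1/p-1/2|<1/n+\eps$ and $\PP$ is bounded on $\L^p$, then
\[
 \bigl\{z(z+\A)^{-1}\PP:\ z\ne0,\ |\arg z|<\theta\bigr\}
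\]
is $\mathcal R$-bounded on $\L^p(\Omega)$ for every $\theta<\pi-\omega$. On $\L^p_\sigma(\Omega)$, the operator $-\A$ generates a bounded analytic semigroup, and $\A$ has maximal regularity and a bounded $\mathrm{H}^\infty$-calculus of every angle larger than $\omega$.

\item \textbf{The classical Stokes operator:} If $A=\mathrm{Id}$ and $n\ge3$, then \textup{(1)} holds with $3/(2n)$ in place of $1/n$.

\item \textbf{Time-dependent coefficients:} If $|1/p-1/2|<1/(n+2)$ and $\PP$ is bounded on $\L^p$, then $(\E_\lambda)_{\lambda>0}$ is $\mathcal R$-bounded on $\L^p(\Omega\times\R)$. If also $p\le2$, then so is $(\lambda\D\E_\lambda)_{\lambda>0}$.

\item \textbf{Necessity:} If $(z(z+\A)^{-1}\PP)_{z>0}$ or $(\E_\lambda)_{\lambda>0}$ is uniformly bounded on $\L^p$, then $\PP$ is bounded on $\L^p$.

\item \textbf{Sharpness:} Let $n\ge3$, let $\Omega$ be a ball, and let $|1/p-1/2|>1/n$. There are real, symmetric, time-independent coefficients for which $(z(z+\A)^{-1}\PP)_{z>0}$ is not uniformly bounded on $\L^p$.
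\end{enumerate}
\end{thm}

Inserting the bounds for $\PP$ from \cite{FMM,GS-convex} that were recalled above gives the following.

\begin{cor}\label{cor:main}
\begin{enumerate}[(i)]
\item In every bounded Lipschitz domain, the conclusions of Theorem~\ref{thm:main}\,\textup{(1)} hold in Taylor's range $3/2-\eps<p<3+\eps$ if $A=\mathrm{Id}$ and $n\le9$, or if $A=A(x)$ is arbitrary and $n\le6$. Those of Theorem~\ref{thm:main}\,\textup{(3)} hold in this range if $A=A(x,t)$ is arbitrary and $n\le3$.
\item In every bounded convex domain, the conclusions of Theorem~\ref{thm:main}\,\textup{(1)} hold for all $1<p<\infty$ if $A=\mathrm{Id}$ and $n=3$, or if $A=A(x)$ is arbitrary and $n=2$.
\end{enumerate}
\end{cor}

By part (5) of the theorem, the restriction $n\le6$ cannot be relaxed. We do not settle the case $A=\mathrm{Id}$ for $n\ge10$. The proof is organized as follows.

\textbf{Estimates on two scales:} After the preparations in Sections~\ref{S2} and \ref{S3}, we prove the central result, Theorem~\ref{thm:column}, in Section~\ref{S4}. It controls local $\L^2$ averages of solutions in $\L^p$ whenever $\PP$ is bounded.

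\textbf{Localization in time:} In Section~\ref{S5} we combine this with a cut-off in time and obtain part (3).

\textbf{Time-independent coefficients:} In Section~\ref{S6} we combine it with local regularity for the steady system and obtain parts (1) and (2). Part (4) is proved there as well.

\textbf{Sharpness and open problems:} Part (5) is proved in Section~\ref{S7}, and Section~\ref{S8} lists what remains open.

\subsection{Notation}

\begin{itemize}
\item Functions on $\Omega$ are extended by zero. For a ball $B$ we abbreviate $\|\cdot\|_B=\|\cdot\|_{\L^2(B)}$, and $aB$ is the concentric dilate.
\item We put $\Avg_{q,r}F(x)=(\fint_{B(x,r)}|F|^q)^{1/q}$ and denote the uncentered maximal operator by $\M$.
\item For finite sequences $F=(F_k)$ of functions and $r=(r_k)$ of radii,
\[
 \|F\|_p=\Bigl\|\Bigl(\sum_k|F_k|^2\Bigr)^{1/2}\Bigr\|_{p},\qquad \|F\|_{p,r}=\bigl\|(\Avg_{2,r_k}F_k)_k\bigr\|_p .
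\]
The second norm is taken over $\R^n$. It is a discrete version of the tent space norms of \cite{CMS}.
\item We fix a radial $0\le\rho\in\mathrm{C}_c^\infty(B(0,1))$ with integral one and put $\rho_r=r^{-n}\rho(\cdot/r)$.
\item We write $2^*=2n/(n-2)$ for $n\geq3$, and $2^\star=2(n+2)/n$.
\end{itemize}

\section{The operators $\A$ and $\HH$: definition and the $\L^2$ theory}\label{S2}

\subsection{Coefficients and operators}

Let $\L^p_\sigma$ be the closure in $\L^p(\Omega)^n$ of the solenoidal test fields, let $\PP$ be the orthogonal projection onto $\L^2_\sigma$, and let $V=\{v\in\mathrm{H}^1_0(\Omega)^n:\Div v=0\}$. Since $\PP$ is self-adjoint, it is bounded on $\L^p$ if and only if it is bounded on $\L^{p'}$.

We assume that $A:\Omega\times\R\to\mathcal L(\C^{n\times n})$ is measurable and that, for some $\nu>0$ and almost every $t$,
\begin{equation}\label{eq:elliptic}
 |A|\le\nu^{-1},\qquad \RE\int_\Omega A(x,t)\nabla v:\overline{\nabla v}\dd x\ge\nu\|\nabla v\|_2^2\qquad(v\in\mathrm{H}^1_0(\Omega)^n).
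\end{equation}
By Korn's inequality this includes the stress $\mu(x,t)(\nabla v+\nabla v^\top)$ for any measurable viscosity $\mu$ between two positive constants.

If $A$ is independent of $t$, then $\A$ is the operator in $\L^2_\sigma$ associated with the form $\langle A\nabla v,\nabla\phi\rangle$ on $V$. We let $\omega<\pi/2$ be the supremum of $|\arg\langle A\nabla v,\nabla v\rangle|$ over $0\neq v\in\mathrm{H}^1_0(\Omega)^n$.

In general, $\Dt$ is the multiplier with symbol $|\tau|^{1/2}$, and $\HH$ maps $\{v\in\L^2(\R;V):\Dt v\in\L^2\}$ into its anti-dual by
\[
 \langle\HH v,\phi\rangle=\langle\partial_tv,\phi\rangle+\langle A\nabla v,\nabla\phi\rangle.
\]
The first pairing is defined through Plancherel's theorem in $t$. The adjoint of $\A$ is of the same type as $\A$, and the adjoint of $\HH$ is of the same type as $\HH$ after a reversal of time.

\subsection{A common formulation}

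We regard all functions as functions of $x$ with values in a Hilbert space $\Hi$, whose norm we denote by $|\cdot|$. There are two cases.
\begin{enumerate}
\item[(A)] $A$ is independent of $t$, $\Hi=\C$, and $Z=z$ with $|z|=\lambda^{-2}$ and $|\arg z|<\theta$. Here $\theta\in(\omega,\pi-\omega)$ is fixed.
\item[(N)] $A$ is arbitrary, $\Hi=\L^2(\R)$, and $Z=\lambda^{-2}+\partial_t$.
\end{enumerate}
In both cases $Z=U\Lambda^2$ with $\Lambda=|Z|^{1/2}$ and a unitary operator $U$ that commutes with $\Lambda$. Moreover,
\begin{equation}\label{eq:Lambda}
 |\Lambda^{-1}h|\le\lambda|h|\qquad(h\in\Hi),
\end{equation}
and in case (N) we also have $|\Dt h|\le|\Lambda h|$. For $v,\phi\in\mathrm{H}^1_0(\Omega;\Hi^n)$ with $\Lambda v,\Lambda\phi\in\L^2$ we put
\[
 \D_\lambda v=(\Lambda v,\nabla v),\qquad \mathfrak b(v,\phi)=\langle U\Lambda v,\Lambda\phi\rangle+\langle A\nabla v,\nabla\phi\rangle.
\]
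The space of all such $v$ with $\Div v=0$ is denoted by $\EE$. In case (N), the next lemma is Kaplan's trick \cite{Kap}; see also \cite{AEN}.

\begin{lem}\label{lem:coercive}
There is an invertible operator $J$ on $\Hi$ that commutes with $U$ and $\Lambda$, has norm at most $2$, and satisfies
\[
 \RE\mathfrak b(v,Jv)\ge c\|\D_\lambda v\|_2^2
\]
for all $v$ as above, solenoidal or not. The constant $c>0$ does not depend on $Z$.
\end{lem}

\begin{proof}
In case (A), the number $z$ and all values $\langle A\nabla v,\nabla v\rangle$ lie in a sector of opening at most $\theta+\omega<\pi$. Let $J$ be the complex number of modulus one on its bisector. In case (N), take $J=1+\frac{\nu^2}{2}U$. Since $\RE U\ge0$, we obtain
$\RE\mathfrak b(v,Jv)\ge\frac{\nu^2}{2}\|\Lambda v\|_2^2+\frac\nu2\|\nabla v\|_2^2$.
\end{proof}

By the Lax--Milgram lemma, for every $Y=(g,F)\in\L^2(\Omega;\Hi^n\times\Hi^{n\times n})$ there is a unique $u\in\EE$ with
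\begin{equation}\label{eq:weak}
 \mathfrak b(u,\phi)=\langle g,\Lambda\phi\rangle+\langle F,\nabla\phi\rangle\qquad(\phi\in\EE),
\end{equation}
and it satisfies
\begin{equation}\label{eq:energy}
 \|\D_\lambda u\|_2\le C\|Y\|_2 .
\end{equation}
We call $u$ a \emph{solution at scale $\lambda$ with data $Y$}. In particular, $1+\lambda^2\HH$ is invertible and $\E_\lambda$ is well defined.

\section{Toolbox for averaged norms and Lipschitz domains}\label{S3}

\subsection{Averaged norms}

We use the inequality $\|(\M F_k)\|_p\le C\|F\|_p$ for $1<p<\infty$, as well as its version with $\ell^q$ in place of $\ell^2$ for $1<q<\infty$ \cite{FS}. We also use the Marcinkiewicz--Zygmund theorem: a bounded operator on $\L^p$ remains bounded on $\L^p$ with values in a Hilbert space.

\begin{lem}\label{lem:avg}
Let $2\le p<s<\infty$ and $a\ge1$. With constants depending only on $n$, $p$ and $s$,
\begin{enumerate}[(i)]
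\item $\|F\|_{p,r}\lesssim\|F\|_p$ and $\|F\|_{p,ar}\lesssim\|F\|_{p,r}$,
\item $\|F\|_p\lesssim\|(\Avg_{s,r_k}F_k)_k\|_p$.
\end{enumerate}
The same holds on $\R^{n+1}$ with parabolic cylinders in place of balls.
\end{lem}

\begin{proof}
Let $0\le w\in\L^{(p/2)'}$. By Fubini's theorem,
\[
 \int(\Avg_{2,ar_k}F_k)^2\,w=\int|F_k|^2\Avg_{1,ar_k}w .
\]
We have $\Avg_{1,ar_k}w(y)\le\M w(y')$ for all $y'\in B(y,r_k)$. Hence the right-hand side is at most $\int|F_k|^2\M w$, and it is also at most $\int(\Avg_{2,r_k}F_k)^2\M w$. Summing in $k$ gives (i). For (ii), we write
\[
 \int|F_k||G_k|=\int\Avg_{1,r_k}(|F_k||G_k|)\le\int(\Avg_{s,r_k}F_k)\,(\M|G_k|^{s'})^{1/s'}
\]
and use duality together with the bound for $\M$ on $\L^{p'/s'}(\ell^{2/s'})$.
\end{proof}

\subsection{Cut-offs and mollifiers for solenoidal fields}\label{sec:patch}

There are constants $r_0\le1$ and $C_0\ge4$ such that the following holds for every ball $B$ of radius $r$ that meets $\Omega$. If $r>r_0$, then $\Omega\subseteq C_0B$. If $r\le r_0$, then there is an open set $\Omega_B$ with
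\[
 2B\cap\Omega\subseteq\Omega_B\subseteq C_0B\cap\Omega
\]
that is star-shaped with respect to a ball of radius $r/C_0$. Indeed, we can take $2B$ if $2B\subseteq\Omega$, and otherwise a cylinder above the boundary graph.

The Sobolev--Poincar\'e inequality holds on $\Omega_B$ with a uniform constant. Bogovski\u\i's operator $\B$ maps each $h\in\L^q(\Omega_B)$ with mean zero, $1<q<\infty$, to a field in $\mathrm{W}^{1,q}_0(\Omega_B)^n$ with
\begin{equation}\label{eq:bog}
 \Div\B h=h,\qquad r^{-1}\|\B h\|_q+\|\nabla\B h\|_q\le C(n,q,C_0)\|h\|_q ;
\end{equation}
see \cite[Section~III.3]{Gal}. Thus $\eta v-\B(v\cdot\nabla\eta)\in V$ whenever $v\in V$ and $\eta\in\mathrm{C}_c^\infty(2B)$.

Next, there are a vector field $\mathbf n\in\mathrm{C}_c^\infty(\R^n)^n$ and $c>0$ such that $\Phi_\ell(x)=x+\ell\,\mathbf n(x)$ satisfies $B(\Phi_\ell(x),2c\ell)\subseteq\Omega$ for all $x\in\overline\Omega$ and all small $\ell>0$; see \cite[Section~2]{EG}. After decreasing $r_0$, this holds for $\ell\le r_0$, and $|D\Phi_\ell-\mathrm{Id}|\le1/2$. Following the construction of commuting mollifiers in \cite{EG}, we define
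\[
 \Sigma_\ell\varphi(y)=\int\rho_{c\ell}\bigl(y-\Phi_\ell(x)\bigr)\,D\Phi_\ell(x)\varphi(x)\dd x\qquad(\varphi\in\L^2_\sigma).
\]
This field is smooth and compactly supported in $\Omega$. It is solenoidal, because
\[
 \Div\Sigma_\ell\varphi(y)=-\int\nabla_x\bigl[\rho_{c\ell}(y-\Phi_\ell(x))\bigr]\cdot\varphi(x)\dd x=0 .
\]
The kernel of $\Sigma_\ell$ is supported in $|x-y|\le C\ell$. It is bounded by $C\ell^{-n}$, its $y$-gradient is bounded by $C\ell^{-n-1}$, and its integral in $x$ is $\mathrm{Id}+O(\ell)$. Hence, for every measurable set $E$ with $C\ell$-neighborhood $E'$,
\begin{align}
 \|\Sigma_\ell\varphi\|_{\L^2(E)}+\ell\|\nabla\Sigma_\ell\varphi\|_{\L^2(E)}&\lesssim\|\varphi\|_{\L^2(E')},\label{eq:Sig1}\\
 |\Sigma_\ell\varphi(y)-\varphi(y)|&\lesssim\ell\sup_{B(y,C\ell)}\bigl(|\nabla\varphi|+|\varphi|\bigr),\label{eq:Sig2}
\end{align}
where the second estimate requires $\varphi$ to be Lipschitz on $B(y,C\ell)$.

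\subsection{Projections of smooth fields}

The projection of a smooth field does not vanish at the boundary, so it is not an admissible test function. The next lemma shows that it is close to one.

\begin{lem}\label{lem:approx}
There are $\sigma,\delta_0\in(0,1)$ and $C$, depending only on $\Omega$, with the following property. Let $R\le r_0$, $\delta\le\delta_0$, $\beta\in\mathrm{C}^2(\R^n)^n$ and $\varphi=\PP(\one_\Omega\beta)$, and put
\[
 N(x)=\Avg_{1,4R}\varphi(x)+\sup_{B(x,4R)}\bigl(|\beta|+R^2|\nabla^2\beta|\bigr).
\]
Then, everywhere on $\R^n$,
\begin{equation}\label{eq:approx}
 \Avg_{2,R}(\Sigma_{\delta R}\varphi)+\delta R\Avg_{2,R}(\nabla\Sigma_{\delta R}\varphi)+\delta^{-\sigma}\Avg_{2,R}(\varphi-\Sigma_{\delta R}\varphi)\le CN .
\end{equation}
\end{lem}

\begin{proof}
Fix $B=B(x,R)$ and write $N=N(x)$ and $\ell=\delta R$.

\emph{Step 1: Higher integrability.}
In $\Omega$ we have $\varphi=\beta-\nabla h$ with $h\in\mathrm{H}^1(\Omega)$, and $\varphi$ is orthogonal to all gradients. Let $B'$ be a ball with $C_0B'\subseteq4B$ that meets $\Omega$. We test with $\nabla(\eta^2(h-h_0))$, where $\eta$ is a cut-off between $B'$ and $2B'$, and $h_0$ is the mean of $h$ on $\Omega_{B'}$. Together with the Sobolev--Poincar\'e inequality on $\Omega_{B'}$, this shows that $w=\one_\Omega|\nabla h|+\sup_{4B}|\beta|$ satisfies
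\[
 \Bigl(\fint_{B'}w^2\Bigr)^{1/2}\le C\Bigl(\fint_{C_0B'}w^{\frac{2n}{n+2}}\Bigr)^{\frac{n+2}{2n}} .
\]
If $B'$ does not meet $\Omega$, this is trivial. In such an inequality the exponent on the left can be raised to some $s>2$ by Gehring's lemma \cite[Chapter~V]{Gia}, and the exponent on the right can be lowered to $1$ \cite{IN}. Consequently,
\begin{equation}\label{eq:meyers}
 \Bigl(\fint_{2B}|\varphi|^s\Bigr)^{1/s}\lesssim N .
\end{equation}
In view of \eqref{eq:Sig1}, this bounds the first two terms in \eqref{eq:approx}.

\emph{Step 2: The boundary layer.}
Let $d(y)=\operatorname{dist}(y,\R^n\setminus\Omega)$ and $\tau=\delta^{1/(2n+2)}$. We take $\delta_0$ so small that the radius $C\ell$ in \eqref{eq:Sig1} and \eqref{eq:Sig2} is at most $\tau R/2$. The set $2B\cap\{0<d<2\tau R\}$ has measure at most $C\tau R^n$, and both $\varphi$ and $\Sigma_\ell\varphi$ vanish outside of $\Omega$. Hence \eqref{eq:Sig1}, H\"older's inequality and \eqref{eq:meyers} give
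\[
 \|\varphi-\Sigma_\ell\varphi\|_{\L^2(B\cap\{d<\tau R\})}\lesssim\tau^{\frac12-\frac1s}R^{n/2}N .
\]

\emph{Step 3: The interior.}
In $\Omega$ we have $\Delta\varphi=\Delta\beta-\nabla\Div\beta$. If $y\in B$ and $d(y)\ge\tau R$, interior estimates for the Laplacian on $B(y,\tau R)$ yield
\[
 \sup_{B(y,\tau R/2)}\bigl(|\varphi|+\tau R|\nabla\varphi|\bigr)\lesssim\tau^{-n}N .
\]
By \eqref{eq:Sig2} and $R\le1$, we get $|\varphi(y)-\Sigma_\ell\varphi(y)|\lesssim\delta\tau^{-n-1}N=\delta^{1/2}N$. Together with Step~2, this bounds the third term in \eqref{eq:approx}.
\end{proof}

\begin{cor}\label{cor:approx}
Let $\kappa\in(0,1)$, let $\psi:\R^n\to\Hi^n$ be bounded, and let $\varphi=\PP(\one_\Omega\,\rho_{\kappa R}*\psi)$. Then \eqref{eq:approx} holds with right-hand side $C_\kappa(\M\varphi+\M\psi)$.
\end{cor}

\begin{proof}
If $\Hi=\C$, then $N\le C_\kappa\Avg_{1,5R}(|\varphi|+|\psi|)$. In general, we apply this to each coordinate in an orthonormal basis of $\Hi$, sum the squares, and use Minkowski's integral inequality.
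\end{proof}

\section{Estimates on two scales}\label{S4}

In this section we work in either of the cases (A) and (N). We use two parameters, $K\ge2$ and $\kappa\in(0,1)$. To a solution $u$ at scale $\lambda$ with data $Y=(g,F)$ we associate
\[
 R=K\lambda,\qquad X=\D_\lambda u,\qquad
 W=\begin{cases}\rho_{\kappa R}*\Lambda u&\text{if }R\le r_0,\\ 0&\text{if }R>r_0.\end{cases}
\]
By \eqref{eq:Lambda}, we have the pointwise bound
\begin{equation}\label{eq:lower}
 R^{-1}|u|\le K^{-1}|X| .
\end{equation}
Constants denoted by $C$ do not depend on $\lambda$, $K$ or $\kappa$.

\subsection{Small scales}

\begin{prop}[Local energy estimate]\label{prop:small}
Let $K\ge1/\kappa$ and $C_1=C_0+1$. Then, everywhere on $\R^n$,
\[
 \Avg_{2,R}X\le C\kappa^{1/2}\Avg_{2,C_1R}X+C\kappa^{-1/2}\bigl(\Avg_{2,C_1R}Y+\Avg_{2,C_1R}W\bigr).
\]
\end{prop}

\begin{proof}
Let $B$ be a ball of radius $R$ that meets $\Omega$ and put $B^*=C_1B$. If $R>r_0$, then $\Omega\subseteq B^*$ and the claim follows from \eqref{eq:energy}.

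Let $R\le r_0$. Take a real $\eta\in\mathrm{C}_c^\infty(2B)$ with $\eta=1$ on $B$ and $|\eta|+R|\nabla\eta|\le C$, and put $\beta=\B(u\cdot\nabla(\eta^2))$. Both $\eta$ and $\B$ commute with operators on $\Hi$. Hence \eqref{eq:bog} and \eqref{eq:lower} give
\begin{equation}\label{eq:beta}
 \|\nabla\beta\|_2\le CK^{-1}\|X\|_{B^*},\qquad \|\Lambda\beta\|_2+R\|\nabla\Lambda\beta\|_2\le C\|X\|_{B^*}.
\end{equation}
Testing \eqref{eq:weak} with $J(\eta^2u-\beta)\in\EE$, we find
\[
 |\mathfrak b(u,J\eta^2u)|\le|\mathfrak b(u,J\beta)|+C\|Y\|_{B^*}\|X\|_{B^*}.
\]
Every term in the difference $\mathfrak b(u,J\eta^2u)-\mathfrak b(\eta u,J\eta u)$ contains a factor $u\otimes\nabla\eta$. By \eqref{eq:lower}, this difference is at most $CK^{-1}\|X\|_{B^*}^2$ in modulus. By \eqref{eq:beta}, the same bound holds for $\langle A\nabla u,J\nabla\beta\rangle$.

The remaining part of $\mathfrak b(u,J\beta)$ is $\langle\Lambda u,\tilde\beta\rangle$ with $\tilde\beta=U^*J\Lambda\beta$. We split it as
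\[
 \langle\Lambda u,\tilde\beta\rangle=\langle W,\tilde\beta\rangle+\langle\Lambda u,\tilde\beta-\rho_{\kappa R}*\tilde\beta\rangle .
\]
The function $\tilde\beta-\rho_{\kappa R}*\tilde\beta$ is supported in $B^*$, and its norm is at most $\kappa R\|\nabla\tilde\beta\|_2\le C\kappa\|X\|_{B^*}$.

We now apply Lemma~\ref{lem:coercive} to $\eta u$ and collect the estimates:
\[
 \|X\|_B^2\le C\Bigl((K^{-1}+\kappa)\|X\|_{B^*}+\|Y\|_{B^*}+\|W\|_{B^*}\Bigr)\|X\|_{B^*}.
\]
The claim follows from Young's inequality.
\end{proof}

\subsection{Large scales}

From now on we consider finitely many solutions $u_k$ at arbitrary scales $\lambda_k$. Accordingly, $R$, $X$, $Y$ and $W$ denote finite sequences.

\begin{prop}[The slowly varying part]\label{prop:large}
Let $2\le p<\infty$ and suppose that $\PP$ is bounded on $\L^p$. If $\delta\le\delta_0$ and $K\ge1/\delta$, then
\[
 \|W\|_p\le C_\kappa\Bigl(\delta^\sigma+\frac1{K\delta}\Bigr)\|X\|_{p,R}+C_\kappa\|Y\|_{p,R},
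\]
where $C_\kappa$ does not depend on $\delta$, $K$ or the solutions.
\end{prop}

\begin{proof}
We may discard the indices with $R_k>r_0$. Let $\psi=(\psi_k)$ consist of bounded $\Hi^n$-valued functions with compact support, and assume $\|\psi\|_{p'}\le1$. Put
\[
 \varphi_k=\PP(\one_\Omega\,\rho_{\kappa R_k}*\psi_k),\qquad \tilde\varphi_k=\Sigma_{\delta R_k}\varphi_k,\qquad N_k=\M\varphi_k+\M\psi_k .
\]
The vector-valued bounds for $\M$ and $\PP$ on $\L^{p'}$ give $\|(N_k)\|_{p'}\le C$.

We fix $k$ and drop it from the notation. Since $\PP\Lambda u=\Lambda u$, we have
\[
 \langle W,\psi\rangle=\langle\Lambda u,\varphi\rangle=\langle\Lambda u,\varphi-\tilde\varphi\rangle+\langle\Lambda u,\tilde\varphi\rangle .
\]
The field $U\Lambda^{-1}\tilde\varphi$ belongs to $\EE$. Using it in \eqref{eq:weak} yields
\[
 \langle\Lambda u,\tilde\varphi\rangle=\langle g,U\tilde\varphi\rangle+\langle F-A\nabla u,U\Lambda^{-1}\nabla\tilde\varphi\rangle .
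\]
By \eqref{eq:Lambda}, it follows that
\[
 |\langle W,\psi\rangle|\le C\int_{\R^n}|X|\bigl(|\varphi-\tilde\varphi|+\lambda|\nabla\tilde\varphi|\bigr)+|Y|\bigl(|\tilde\varphi|+\lambda|\nabla\tilde\varphi|\bigr).
\]
For any two functions we have $\int|a||b|\le\int\Avg_{2,R}a\,\Avg_{2,R}b$. Since $\lambda/(\delta R)=1/(K\delta)\le1$, Corollary~\ref{cor:approx} gives
\[
 |\langle W,\psi\rangle|\le C_\kappa\int_{\R^n}\Bigl[\Bigl(\delta^\sigma+\frac1{K\delta}\Bigr)\Avg_{2,R}X+\Avg_{2,R}Y\Bigr]N .
\]
We sum in $k$, use the Cauchy--Schwarz and H\"older inequalities, and take the supremum over $\psi$.
\end{proof}

\subsection{Combining the two scales}

\begin{thm}\label{thm:column}
Let $2\le p<\infty$ and suppose that $\PP$ is bounded on $\L^p$. There are $K\ge2$ and $C$ such that
\[
 \|(\D_{\lambda_k}u_k)_k\|_{p,K\lambda}\le C\|(Y_k)_k\|_{p,K\lambda}
\]
for all finite sequences of solutions $u_k$ at scales $\lambda=(\lambda_k)$ with data $Y_k$.
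\end{thm}

\begin{proof}
The norm $\|X\|_{p,R}$ is finite, because each $X_k$ is square integrable and has bounded support. Proposition~\ref{prop:small} and Lemma~\ref{lem:avg}\,(i) give
\[
 \|X\|_{p,R}\le C\kappa^{1/2}\|X\|_{p,R}+C\kappa^{-1/2}\bigl(\|Y\|_{p,R}+\|W\|_p\bigr).
\]
We fix $\kappa$ with $C\kappa^{1/2}\le1/4$ and insert Proposition~\ref{prop:large}. Then we choose first $\delta$ and afterwards $K\ge\max(2,1/\kappa,1/\delta)$ such that
\[
 C\kappa^{-1/2}C_\kappa\Bigl(\delta^\sigma+\frac1{K\delta}\Bigr)\le\frac14 .
\]
All terms with $X$ on the right can now be absorbed.
\end{proof}

\section{Time-dependent coefficients}\label{S5}

In case (N), Theorem~\ref{thm:column} is an estimate on entire columns $B\times\R$. We now localize it in time. As in \cite[Section~4]{BEK}, the commutator of $\HH$ with a function of $t$ is a multiplication operator, whereas the commutator with $\Dt$ has a tail. We measure this tail with the weight
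\[
 w_T(t)=T^{-1}(1+|t|/T)^{-3/2}.
\]

\begin{lem}\label{lem:comm}
Let $T>0$, $t_0\in\R$ and $\chi(t)=\mathrm e^{-|t-t_0|/T}$. For $g\in\L^2(\R)$ we have
\[
 T^{-1}\|\chi g\|_2^2+\|[\chi,\Dt]g\|_2^2\le C\int_\R|g(t)|^2w_T(t-t_0)\dd t .
\]
\end{lem}

\begin{proof}
By scaling we may assume $T=1$ and $t_0=0$. The bound for the first term is clear. The commutator has kernel $c(\chi(t')-\chi(t))|t-t'|^{-3/2}$, and
\[
 |\chi(t)-\chi(t')|\le\min(1,|t-t'|)\bigl(\chi(t)+\chi(t')\bigr).
\]
With the integrable function $m(t)=\min(|t|^{-1/2},|t|^{-3/2})$, we obtain
\[
 |[\chi,\Dt]g|\lesssim m*|\chi g|+\chi\cdot(m*|g|).
\]
The first term is handled by Young's inequality. By the Cauchy--Schwarz inequality, the squared norm of the second is at most $\|m\|_1\int|g|^2\,(m*\chi^2)$. Finally, $m*\chi^2\lesssim w_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(3)]
Let $2\le p<2^\star$. Given finitely many $\lambda_k>0$ and $G_k=(f_k,F_k,g_k)$ in $(\L^2\cap\L^p)(\Omega\times\R)$, let $u_k\in\EE$ solve
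\[
 (\lambda_k^{-2}+\HH)u_k=\lambda_k^{-1}f_k-\Div F_k+\Dt g_k .
\]
We shall prove that
\begin{equation}\label{eq:N-goal}
 \|(\lambda_k^{-1}u_k)_k\|_p\le C\|(G_k)_k\|_p,
\end{equation}
with norms taken on $\R^{n+1}$. This means that $(\E_\lambda)$ and $(\lambda(1+\lambda^2\HH)^{-1}\D^*)$ are $\mathcal R$-bounded on $\L^p$. Applying it to the adjoint of $\HH$ and dualizing gives the assertions for exponents in $((2^\star)',2]$.

\emph{Step 1: Cutting off in time.}
Let $K$ be as in Theorem~\ref{thm:column}, let $L\ge1$, and put $R_k=K\lambda_k$ and $T_k=L\lambda_k^2$. Fix $t_0\in\R$ and define
\[
 \chi_k(t)=\mathrm e^{-|t-t_0|/T_k},\qquad v_k=T_k^{-1/2}\chi_ku_k .
\]
Multiplication by a bounded Lipschitz function of $t$ preserves $\EE$, and $\HH(\chi_ku_k)=\chi_k\HH u_k+\chi_k'u_k$. Hence $v_k$ is a solution at scale $\lambda_k$ with data
\[
 Y_k=T_k^{-1/2}\Bigl(\Lambda^{-1}\bigl(\lambda_k^{-1}\chi_kf_k+\Dt(\chi_kg_k)+[\chi_k,\Dt]g_k+\chi_k'u_k\bigr),\ \chi_kF_k\Bigr).
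\]
We have $|\chi_k'|=\chi_k/T_k$, and $\Lambda^{-1}\Dt$ is a contraction. By \eqref{eq:Lambda} and Lemma~\ref{lem:comm}, for almost every $y$,
\[
 |Y_k(y)|\le C\Bigl(\int_\R|G_k(y,t)|^2w_{T_k}(t-t_0)\dd t\Bigr)^{1/2}+L^{-1}|\Lambda v_k(y)| .
\]
We insert this into Theorem~\ref{thm:column} and fix $L$ so large that the last term can be absorbed. The result is
\begin{equation}\label{eq:slice}
 \|(\D_{\lambda_k}v_k)_k\|_{p,R}\le C\|(\mathcal T_k(\cdot,t_0))_k\|_p,
\end{equation}
with norms taken on $\R^n$, where
\[
 \mathcal T_k(x,t_0)^2=\fint_{B(x,R_k)}\int_\R|G_k(y,t)|^2w_{T_k}(t-t_0)\dd t\dd y .
\]

\emph{Step 2: Parabolic cylinders.}
We use the Sobolev inequality $\|v\|_{2^\star}\lesssim\|\D v\|_2$, valid for $v\in\L^2(\R^{n+1})$ with $\D v\in\L^2$; see \cite[Section~6]{BEK}. We apply it to $\eta v_k$, where $\eta$ is a spatial cut-off between $B(x,\lambda_k)$ and $B(x,2\lambda_k)$. On the cylinder
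\[
 \Delta_k(x,t_0)=B(x,\lambda_k)\times(t_0-\lambda_k^2,t_0+\lambda_k^2)
\]
we have $\chi_k\ge1/\mathrm e$. Since $(n+2)/2^\star=n/2$, and since $K$ and $L$ are now fixed, we obtain
\[
 \Bigl(\fint_{\Delta_k(x,t_0)}|\lambda_k^{-1}u_k|^{2^\star}\Bigr)^{1/2^\star}\le C\Avg_{2,R_k}(\D_{\lambda_k}v_k)(x).
\]
We combine this with \eqref{eq:slice}, take $p$th powers and integrate in $t_0$. As $p<2^\star$, the parabolic version of Lemma~\ref{lem:avg}\,(ii) gives
\[
 \|(\lambda_k^{-1}u_k)_k\|_p\le C\|(\mathcal T_k)_k\|_p .
\]

\emph{Step 3: Time-stretched regions.}
Let $\M_t$ and $\M_x$ be the maximal operators in the separate variables. The weights $w_T$ are even, decreasing in $|t|$, and have integral independent of $T$. Hence, for $0\le h\in\L^{(p/2)'}(\R^{n+1})$,
\[
 \iint\sum_k\mathcal T_k^2\,h\le C\iint\sum_k|G_k|^2\,\M_t\M_xh\le C\|(G_k)_k\|_p^2\,\|h\|_{(p/2)'} .
\]
This proves \eqref{eq:N-goal}.
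\end{proof}

\section{Time-independent coefficients}\label{S6}

\subsection{Local regularity for the steady system}

For $q\ge2$ we consider the following property.
\begin{enumerate}
\item[$(\mathrm W_q)$] If $F\in\L^q$ and $v\in V$ satisfy $\langle A\nabla v,\nabla\phi\rangle=\langle F,\nabla\phi\rangle$ for all $\phi\in V$, then $\|\nabla v\|_q\le C\|F\|_q$.
\end{enumerate}
By interpolation, it passes from $q$ to all exponents in $[2,q]$. We need two instances of it.

First, $(\mathrm W_q)$ always holds for some $q>2$. Indeed, let $V^q$ be the solenoidal subspace of $\mathrm{W}^{1,q}_0(\Omega)^n$. These spaces form a complex interpolation scale, because Bogovski\u\i's operator on $\Omega$ provides the common projection $1-\B\Div$. The map $\A:V^q\to(V^{q'})^*$ is bounded for all $q$ and invertible for $q=2$. By Shneiberg's theorem \cite{Shn}, invertibility is an open condition along such scales.

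Second, if $A=\mathrm{Id}$ and $n\ge3$, then $(\mathrm W_q)$ holds for some $q>2n/(n-1)$. This is a theorem of Brown and Shen \cite{BS} for $n=3$ and of Geng and Kilty \cite{GK} in general.

\begin{lem}\label{lem:local}
Let $s<\infty$. If $n\ge3$, assume that $(\mathrm W_q)$ holds for some $q\in[2,2^*]$ with $1/s\ge1/q-1/n$. If $u\in V$ and $h\in\L^2(\Omega)^n$ satisfy $\langle A\nabla u,\nabla\phi\rangle=\langle h,\phi\rangle$ for all $\phi\in V$, then
\[
 \Avg_{s,r}u\le C\Avg_{2,C_0r}\bigl(|u|+r|\nabla u|+r^2|h|\bigr)\qquad(r>0).
\]
\end{lem}

\begin{proof}
For $n=2$ this is Sobolev's embedding. Let $n\ge3$ and let $B$ be a ball of radius $r$ that meets $\Omega$. If $r\le r_0$, let $\eta$ be a cut-off between $B$ and $2B$, and put $\beta(w)=\B(w\cdot\nabla\eta)$ for $w\in V$. If $r>r_0$, put $\eta=1$ and $\beta=0$. All inequalities below, including $(\mathrm W_q)$, are invariant under dilations. We may therefore assume $r=1$, and we put
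\[
 S=\|u\|_{C_0B}+\|\nabla u\|_{C_0B}+\|h\|_{C_0B}.
\]

Let $v=\eta u-\beta(u)\in V$. For $\phi\in V$, we test the equation for $u$ with $\eta\phi-\beta(\phi)$ and find
\begin{align*}
 \langle A\nabla v,\nabla\phi\rangle
 &=\langle h,\eta\phi-\beta(\phi)\rangle+\langle A\nabla u,\nabla\beta(\phi)-\phi\otimes\nabla\eta\rangle\\
 &\qquad+\langle A(u\otimes\nabla\eta-\nabla\beta(u)),\nabla\phi\rangle .
\end{align*}
Since $2\le q\le2^*$, Sobolev's inequality gives $\|\phi\|_{C_0B}\lesssim\|\nabla\phi\|_{q'}$ and $\|u\|_{\L^q(C_0B)}\lesssim S$. By \eqref{eq:bog}, the right-hand side above is at most $CS\|\nabla\phi\|_{q'}$ in modulus. By the Hahn--Banach theorem it equals $\langle F,\nabla\phi\rangle$ for some $F$ with $\|F\|_q\lesssim S$. Now $(\mathrm W_q)$ yields
\[
 \|\nabla(\eta u)\|_q\le\|\nabla v\|_q+\|\nabla\beta(u)\|_q\lesssim S .
\]
As $\eta u$ is supported in $C_0B$, Sobolev's inequality gives $\|\eta u\|_s\lesssim S$.
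\end{proof}

\subsection{Resolvent bounds}

Let $I=(1,\infty)$ if $n=2$. If $n\ge3$, fix $q\in(2,2^*]$ such that $(\mathrm W_q)$ holds for $A$ and $A^*$, and let $I$ be the open interval of all $p\in(1,\infty)$ with
\[
 \Bigl|\frac1p-\frac12\Bigr|<\frac1n+\frac12-\frac1q .
\]
The right-hand side always exceeds $1/n$. For $A=\mathrm{Id}$ we can choose $q$ such that it exceeds $3/(2n)$. Hence parts (1) and (2) of Theorem~\ref{thm:main} follow from the next two propositions.

\begin{prop}\label{prop:res}
Let $p\in I$, suppose that $\PP$ is bounded on $\L^p$, and let $\theta<\pi-\omega$. Then $\{z(z+\A)^{-1}\PP:z\neq0,\ |\arg z|<\theta\}$ is $\mathcal R$-bounded on $\L^p$. In particular, $-\A$ generates a bounded analytic semigroup on $\L^p_\sigma$ and has maximal $\L^r$-regularity for all $1<r<\infty$.
\end{prop}

\begin{proof}
By duality we may assume $p\ge2$. Let $u_k=(z_k+\A)^{-1}\PP f_k$ and $\lambda_k=|z_k|^{-1/2}$. Then $\lambda_k^{-1}u_k$ is a solution at scale $\lambda_k$ with data $(f_k,0)$ in case (A). Theorem~\ref{thm:column} and Lemma~\ref{lem:avg}\,(i) give
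\[
 \bigl\|\bigl(|z_k|u_k,\ |z_k|^{1/2}\nabla u_k\bigr)_k\bigr\|_{p,K\lambda}\le C\|(f_k)_k\|_p .
\]
Since $p\in I$, Lemma~\ref{lem:local} applies with some $s>p$. We use it with $r=K\lambda_k$ and $h=f_k-z_ku_k$ to get
\[
 \Avg_{s,K\lambda_k}(z_ku_k)\le C\Avg_{2,C_0K\lambda_k}\bigl(|z_k||u_k|+|z_k|^{1/2}|\nabla u_k|+|f_k|\bigr).
\]
Both parts of Lemma~\ref{lem:avg} now yield $\|(z_ku_k)_k\|_p\le C\|(f_k)_k\|_p$.

Thus the realization of $\A$ in $\L^p_\sigma$ is $\mathcal R$-sectorial of angle at most $\omega<\pi/2$. This gives the semigroup, and by Weis's theorem \cite{Weis} it implies maximal regularity.
\end{proof}

\subsection{The functional calculus}

We compare $\A$ with a Euclidean Littlewood--Paley decomposition. Comparisons of this kind go back to \cite{KKW,KW}.

\begin{prop}\label{prop:calculus}
Let $p$ be as in Proposition~\ref{prop:res} and let $\vartheta\in(\omega,\pi)$. Then $\|b(\A)f\|_p\le C\|b\|_\infty\|f\|_p$ for all $f\in\L^2_\sigma\cap\L^p$ and all bounded holomorphic functions $b$ on $\{|\arg z|<\vartheta\}$.
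\end{prop}

\begin{proof}
Put $Q_\lambda=\lambda^2\A(1+\lambda^2\A)^{-2}\PP$. Let $P_\mu$ be the convolution with $\mu^{-n}\zeta(\cdot/\mu)$, where $\zeta$ is a multiple of $\Delta\rho$, normalized such that $\int_0^\infty P_\mu^2\frac{\mathrm d\mu}{\mu}=1$ on $\L^2(\R^n)$.

\emph{Step 1: Almost orthogonality.}
We claim that
\begin{equation}\label{eq:ortho}
 \|Q_\lambda\one_\Omega P_\mu f\|_2\le C\min(\lambda/\mu,\mu/\lambda)^{\sigma/2}\|f\|_2 .
\end{equation}
By \eqref{eq:energy}, we have $\|Q_\lambda\Div F\|_2\lesssim\lambda^{-1}\|F\|_2$, and $\|Q_\lambda v\|_2\lesssim\lambda\|\nabla v\|_2$ for $v\in V$. The first bound settles the case $\mu\le\lambda$, since $P_\mu f=\mu\Div F$ with $\|F\|_2\lesssim\|f\|_2$.

For $\mu>\lambda$ we use Lemma~\ref{lem:approx} with $\beta=P_\mu f$ and $R=\min(\mu,r_0)$. The supremum in the definition of $N$ is at most $C\Avg_{2,5\mu}f$. Hence both $\|\varphi\|_2$ and the $\L^2$ norm of $N$ on the $R$-neighborhood of $\Omega$ are at most $C(R/\mu)^{n/2}\|f\|_2$. We split $\varphi=(\varphi-\Sigma_{\delta R}\varphi)+\Sigma_{\delta R}\varphi$ and integrate the square of \eqref{eq:approx} to obtain
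\[
 \|Q_\lambda\varphi\|_2\lesssim\min\Bigl(1,\ \delta^\sigma+\frac{\lambda}{\delta R}\Bigr)\Bigl(\frac R\mu\Bigr)^{n/2}\|f\|_2 .
\]
The choice $\delta=\min(\delta_0,(\lambda/R)^{1/2})$ gives \eqref{eq:ortho}.

\emph{Step 2: Square functions.}
The projection $\PP$ is bounded on $\L^p$ if and only if the Neumann Laplacian is invertible from $\mathrm{W}^{1,p}(\Omega)/\C$ to the dual of $\mathrm{W}^{1,p'}(\Omega)/\C$. By Shneiberg's theorem this is an open condition on $p$. Hence Proposition~\ref{prop:res} applies to some $p_1$ on the same side of $2$ as $p$ and farther away from it.

For $a>0$, consider the operator
\[
 (h_\lambda)_{\lambda>0}\longmapsto(Q_\lambda\one_\Omega P_{a\lambda}h_\lambda)_{\lambda>0}.
\]
It is bounded on $\L^{p_1}(\L^2(\frac{\mathrm d\lambda}{\lambda}))$, uniformly in $a$, because $(Q_\lambda)$ is $\mathcal R$-bounded and $|P_\mu h|\lesssim\M h$. We interpolate with \eqref{eq:ortho}. On $\L^p(\L^2(\frac{\mathrm d\lambda}{\lambda}))$ its norm is then at most $C\min(a,1/a)^{\sigma'}$ for some $\sigma'>0$. Since
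\[
 Q_\lambda f=\int_0^\infty Q_\lambda\one_\Omega P_{a\lambda}(P_{a\lambda}f)\,\frac{\mathrm da}{a},
\]
the classical Littlewood--Paley inequality yields
\begin{equation}\label{eq:sf}
 \Bigl\|\Bigl(\int_0^\infty|Q_\lambda f|^2\,\frac{\mathrm d\lambda}{\lambda}\Bigr)^{1/2}\Bigr\|_p\le C\|f\|_p .
\end{equation}
The same holds for $Q_\lambda^*$ on $\L^{p'}$.

\emph{Step 3: Conclusion.}
For $g\in\L^2\cap\L^{p'}$, the functional calculus on $\L^2_\sigma$ gives
\[
 \langle b(\A)f,g\rangle=c\int_0^\infty\bigl\langle(b(\A)Q_\lambda)\,Q_\lambda f,\ Q_\lambda^*g\bigr\rangle\,\frac{\mathrm d\lambda}{\lambda}.
\]
By Cauchy's formula, $b(\A)Q_\lambda$ is an integral of the operators in Proposition~\ref{prop:res} against a measure of total variation at most $C\|b\|_\infty$. These operators are therefore $\mathcal R$-bounded with constant $C\|b\|_\infty$. The claim now follows from \eqref{eq:sf}.
\end{proof}

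\subsection{The necessary condition}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(4)]
For $f\in\EE$, estimate \eqref{eq:energy} in case (N) gives $\|f-\E_\lambda f\|_2\lesssim\lambda\|\D f\|_2$. By density, $\E_\lambda f\to\PP f$ in $\L^2$ as $\lambda\to0$ for every $f\in\L^2$. In the same way, $z(z+\A)^{-1}\PP f\to\PP f$ as $z\to\infty$. Fatou's lemma now gives the claim. In the time-dependent case, we apply it to products of a function of $x$ and a function of $t$.
\end{proof}

\section{Sharpness in dimension $n\ge3$}\label{S7}

We construct a solenoidal variant of De Giorgi's unbounded solution \cite{DG}, using a swirl in place of his radial field.

\begin{lem}\label{lem:example}
Let $n\ge3$ and $0<\gamma<(n-2)/2$, and put
\[
 u(x)=|x|^{-\gamma-1}(-x_2,x_1,0,\dots,0).
\]
There are real, symmetric, bounded and uniformly positive definite coefficients $A$, smooth away from the origin, such that $\Div(A\nabla u)=0$ in $\R^n$.
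\end{lem}

\begin{proof}
Write $x=ry$ with $|y|=1$, so that $u=r^{-\gamma}\xi(y)$ with $\xi(y)=(-y_2,y_1,0,\dots,0)$. Operators on the sphere carry an index $S$ and act on each row. We have
\[
 \Delta_S\xi=-(n-1)\xi,\qquad|\nabla_S\xi|^2=2-|\xi|^2 .
\]
Where $\xi\ne0$, put $T_0=|\xi|\nabla_S(\xi/|\xi|)$. Then $\xi^\top T_0=0$ and $T_0:\nabla_S\xi=1$. Let $\zeta\ge0$ be smooth on the sphere, equal to $0$ near $\{\xi=0\}$ and equal to $1$ on $\{|\xi|^2\ge1/n\}$. For $\eps>0$ define
\[
 T=\zeta T_0+\eps\nabla_S\xi,\qquad G=r^{-\gamma-1}\Bigl(T-\frac{\Div_ST}{n-2-\gamma}\otimes y\Bigr).
\]
In polar coordinates we see that $\Div G=0$ away from the origin. Since $\gamma+1<n-1$, this holds in all of $\R^n$.

Put $a=\gamma/(n-2-\gamma)$, so that $0<a<1$. From $\nabla u=r^{-\gamma-1}(\nabla_S\xi-\gamma\,\xi\otimes y)$ and $\xi\cdot\Div_S(\zeta T_0)=-\zeta$ we get
\[
 r^{2\gamma+2}\,G:\nabla u=T:\nabla_S\xi+a\,\xi\cdot\Div_ST\ge(1-a)\zeta+\eps(2-n|\xi|^2).
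\]
For $\eps<(1-a)/n$, the right-hand side is positive on the whole sphere. We can thus define
\[
 A\Xi=\frac{G:\Xi}{G:\nabla u}\,G+\Xi-\frac{\nabla u:\Xi}{|\nabla u|^2}\,\nabla u .
\]
This tensor is symmetric and positive definite, and $A\nabla u=G$. It is smooth away from the origin and homogeneous of degree zero, so its bounds are uniform.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(5)]
Let $\Omega$ be centered at the origin. Our coefficients will be real and symmetric, so by duality we may assume $p>2^*$. Pick $p_1\in(2^*,p)$ and apply Lemma~\ref{lem:example} with $\gamma=n/p_1$. Let $\chi\in\mathrm{C}_c^\infty(\Omega)$ be radial and equal to $1$ near the origin. Then $v=\chi u$ belongs to $V$ but not to $\L^{p_1}$, and $\A v=\PP f$ with $f=-\Div(A\nabla v)\in\mathrm{C}_c^\infty(\Omega)^n$.

Suppose that $S_z=z(z+\A)^{-1}\PP$ is bounded on $\L^p$, uniformly in $z>0$. By Poincar\'e's inequality, its norm on $\L^2$ tends to zero as $z\to0$. By interpolation, there is $z>0$ for which $S_z$ has norm less than one on both $\L^2$ and $\L^{p_1}$. But then
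\[
 v=z^{-1}\sum_{j\ge1}S_z^jf\in\L^{p_1},
\]
which is a contradiction.
\end{proof}

\section{Open problems}\label{S8}

\begin{enumerate}[(1.)]
\item \textbf{High dimensions:} Does the classical Stokes operator satisfy \eqref{eq:goal} in Taylor's range when $n\ge10$? Does it do so for all $p$ in convex domains when $n\ge4$? Theorem~\ref{thm:column} holds in every dimension, so what is missing is local $\L^p$ regularity for the steady system.
\item \textbf{The non-autonomous threshold:} Does Theorem~\ref{thm:main}\,(3) extend slightly beyond $|1/p-1/2|=1/(n+2)$, and is this number optimal? Both statements are true for the equations on $\R^{n+1}$, $n\geq2$, studied in \cite{BEK}.
\item \textbf{Scalar viscosity:} The coefficients in Section~\ref{S7} are anisotropic. Is $1/n$ still optimal for stresses of the form $\mu(x)(\nabla u+\nabla u^\top)$?
\end{enumerate}

\end{document}
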